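\documentclass{amsart}

\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cf}{\mathrm{cf}}
\newcommand{\nacc}{\mathrm{nacc}}
\newcommand{\acc}{\mathrm{acc}}
\newcommand{\GCH}{\mathrm{GCH}}
\newcommand{\mc}{\mathcal}

\begin{document}
\title{Souslin trees from narrow squares and from diamond}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We give two new sufficient conditions for the existence of higher Souslin trees.
  First, if $\mu$ is a singular strong limit cardinal and $2^\mu = \mu^+$, then
  $\square(\mu^+, {<}\mu)$ yields a $\mu^+$-Souslin tree. This solves a problem of Rinot and
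  answers Schimmerling's question of whether $\GCH + \square_{\aleph_\omega, \omega}$
  yields an $\aleph_{\omega+1}$-Souslin tree. Second, if $\kappa$ is strongly inaccessible
  and not Mahlo, then $\diamondsuit(\kappa)$ by itself yields a $\kappa$-Souslin tree.
\end{abstract}
\maketitle

\section{Introduction}

This paper settles questions of Schimmerling and Rinot about how much square is needed to
build a Souslin tree. We first recall the objects involved.

Throughout, $\kappa$ is a regular, uncountable cardinal. A \emph{$\kappa$-Souslin tree} is a
tree of height $\kappa$ in which all chains and antichains have size less than $\kappa$. An
ordinal $\alpha > 0$ is a \emph{limit point} of a set of ordinals $X$ if
$\sup(X \cap \alpha) = \alpha$. We write $\acc(X)$ for the set of limit points of $X$ that belong
to $X$, and $\nacc(X)$ for $X \setminus \acc(X)$. The set of ordinals below $\kappa$ of
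cofinality $\lambda$ is $S^\kappa_\lambda$, and $S^\kappa_{>\lambda}$ and
$S^\kappa_{\neq \lambda}$ have the analogous meanings. A set $S \subseteq \kappa$ \emph{reflects} at an
ordinal $\beta < \kappa$ of uncountable cofinality if $S \cap \beta$ is stationary in $\beta$.

\begin{definition}
  A \emph{coherent sequence of width ${<}\lambda$} on $\kappa$ is a sequence
  $\vec{\mc C} = \langle \mc C_\alpha \mid \alpha \in \acc(\kappa) \rangle$ such that:
  \begin{enumerate}
    \item each $\mc C_\alpha$ is a non-empty family of fewer than $\lambda$ clubs in $\alpha$;
    \item if $C \in \mc C_\beta$ and $\alpha \in \acc(C)$, then $C \cap \alpha \in \mc C_\alpha$.
  \end{enumerate}
  It is a \emph{$\square(\kappa, {<}\lambda)$-sequence} if it has no \emph{thread}, that is, no club
  $D \subseteq \kappa$ with $D \cap \alpha \in \mc C_\alpha$ for all $\alpha \in \acc(D)$. It is a
  \emph{$\square_{\mu, <\lambda}$-sequence} if $\kappa = \mu^+$ and all of its clubs have order type
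  at most $\mu$.
\end{definition}

The principles $\square(\kappa, {<}\lambda)$ and $\square_{\mu, <\lambda}$ assert that such sequences
exist; they go back to Jensen \cite{jensen}, Todorcevic (see \cite{todorcevic}), and Schimmerling
\cite{schimmerling}. One writes $\lambda$ in place of ${<}\lambda^+$ and omits the width when it is $1$.
The principle $\square_{\mu, \mu}$ is the weak square $\square^*_\mu$. Every
$\square_{\mu, <\lambda}$-sequence is a $\square(\mu^+, {<}\lambda)$-sequence.

Our trees will be obtained through the following principle.

\begin{definition}[Brodsky--Rinot, \cite{br_micro_one}]
  Suppose $S \subseteq \kappa$ is stationary. $\boxtimes^-(S, {<}\kappa)$ asserts that there is a
  coherent sequence $\langle \mc E_\alpha \mid \alpha \in \acc(\kappa) \rangle$ of width ${<}\kappa$
  such that, for every cofinal $A \subseteq \kappa$, some limit ordinal $\alpha \in S$ satisfies
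  $\sup(\nacc(E) \cap A) = \alpha$ for all $E \in \mc E_\alpha$.
\end{definition}

\begin{fact}[Brodsky--Rinot, \cite{br_more}, \cite{br_micro_two}] \label{tree_fact}
  If $\boxtimes^-(\kappa, {<}\kappa)$ and $\diamondsuit(\kappa)$ hold, then there is a
  $\kappa$-Souslin tree.
\end{fact}

In \cite{br_more}, the principle $\boxtimes^-(\kappa, {<}\kappa)$ is called $\boxtimes^*(\kappa)$. It
follows from $\boxtimes^-(S, {<}\kappa)$ for any $S$.

\subsection{Successors of singular cardinals}

Let $\mu$ be singular. Jensen's construction \cite{jensen}, together with later results on diamond,
gives a $\mu^+$-Souslin tree from $\GCH + \square_\mu$. Schimmerling \cite{schimmerling_question} asked
how far the width of the square sequence can be increased. The following instance is recorded under his
name as Question 15 of Rinot's survey \cite{rinot_survey}.

\begin{question}[Schimmerling] \label{schimmerling_q}
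  Does $\GCH + \square_{\aleph_\omega, \omega}$ imply that there is an $\aleph_{\omega+1}$-Souslin tree?
\end{question}

Jensen's method seals antichains along a non-reflecting stationary set, and so it is not available here:
Cummings, Foreman, and Magidor \cite{cfm} showed that $\square_{\aleph_\omega, \omega}$ is compatible with
the reflection of all stationary subsets of $\aleph_{\omega+1}$. Lambie-Hanson \cite{lh} built such a
model in which $\GCH$ holds and the generic square sequence has the guessing property of $\boxtimes^-$,
so reflection is not in itself an obstacle to a positive answer.

There has also been substantial progress in ZFC. Rinot \cite{rinot_gch} proved that
$\GCH + \square(\mu^+)$ yields a $\mu^+$-Souslin tree for every uncountable $\mu$, and in
\cite{rinot_regular} he reduced $\square(\mu^+)$ to $\square(\mu^+, {<}\mu)$ when $\mu$ is regular.
For singular $\mu$, still under $\GCH$, Brodsky and Rinot obtained a distributive $\mu^+$-Aronszajn tree
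from $\square(\mu^+, {<}\mu)$ in \cite{br_distributive}, and a $\mu^+$-Souslin tree from $\square^*_\mu$
together with a non-reflecting stationary subset of $S^{\mu^+}_{\neq \cf(\mu)}$ in \cite{br_remark}.
This left the following generalization of Question \ref{schimmerling_q}.

\begin{question}[Rinot, {\cite[Problem 6]{rinot_jonsson}}] \label{rinot_q}
  If $\mu$ is singular, does $\GCH + \square(\mu^+, {<}\mu)$ imply that there is a $\mu^+$-Souslin tree?
\end{question}

We show that both answers are positive. In fact, the square sequence needs to be narrow only on a set that
carries a diamond sequence.

\begin{theorem} \label{main_thm}
  Suppose $\mu$ is a singular strong limit cardinal, $\vec{\mc C}$ is a $\square(\mu^+, \mu)$-sequence,
  $S \subseteq \{\alpha \in \acc(\mu^+) \mid |\mc C_\alpha| < \mu\}$, and $\diamondsuit(S)$ holds. Then
  $\boxtimes^-(S, {<}\mu^+)$ holds, and hence there is a $\mu^+$-Souslin tree.
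\end{theorem}

By a theorem of Shelah \cite{shelah_diamonds}, if $\mu$ is uncountable and $2^\mu = \mu^+$, then
$\diamondsuit(S)$ holds for every stationary $S \subseteq S^{\mu^+}_{\neq \cf(\mu)}$. We therefore obtain the following.

\begin{corollary} \label{main_cor}
  Suppose $\mu$ is a singular strong limit cardinal and $2^\mu = \mu^+$. If $\square(\mu^+, {<}\mu)$ holds,
  and in particular if $\square_{\mu, <\mu}$ holds, then there is a $\mu^+$-Souslin tree.
\end{corollary}

Together with \cite{rinot_regular}, this shows that $\GCH + \square(\mu^+, {<}\mu)$ yields a
$\mu^+$-Souslin tree for every uncountable cardinal $\mu$.

\subsection{Inaccessible cardinals}

Jensen proved that $\diamondsuit(\omega_1)$ yields an $\omega_1$-Souslin tree. At a strongly inaccessible
cardinal, the classical construction uses $\diamondsuit(S)$ for a set $S$ that reflects nowhere; see
\cite{br_micro_two} for a discussion and a weakening of the guessing hypothesis. Lambie-Hanson \cite{lh}
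forced a Souslin tree at the least inaccessible cardinal together with diamond and the reflection of all
stationary sets, by adding a generic square sequence. We show that diamond alone already gives a tree there.

\begin{theorem} \label{inacc_thm}
  Suppose $\kappa$ is strongly inaccessible, $S \subseteq \kappa$ reflects at no strongly inaccessible
  cardinal, and $\diamondsuit(S)$ holds. Then $\boxtimes^-(S, {<}\kappa)$ holds, and hence there is a
  $\kappa$-Souslin tree.
\end{theorem}

If $\kappa$ is not Mahlo, we can take $S$ to be a club containing no strongly inaccessible cardinals.

\begin{corollary}
  If $\kappa$ is strongly inaccessible and not Mahlo, then $\diamondsuit(\kappa)$ implies that there is a
  $\kappa$-Souslin tree.
\end{corollary}

\begin{remark}
  Some restriction on $S$ is necessary in Theorem \ref{inacc_thm}, since a measurable cardinal satisfies
  diamond and has the tree property. The proof of Theorem \ref{main_thm} depends on the narrow levels of
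  $\vec{\mc C}$ and says nothing about $\GCH + \square^*_\mu$ alone.
\end{remark}

Several of our tools are borrowed. We use a version of Todorcevic's walks \cite{todorcevic}. Iterating
counterexamples until the relevant data stabilize is Shelah's method for club guessing \cite{shelah_ca},
which was adapted to wide sequences in \cite{br_distributive} and \cite{rinot_regular}. The use of
Engelking--Kar{\l}owicz functions \cite{ek} to choose one point from each gap of a club comes from
\cite{rinot_regular}. The new step is to enlarge each club until it reaches places with enough room to
meet all of the guesses made at its limit points, including the limit points created by the enlargement.
This is easiest to see at an inaccessible cardinal, so we prove Theorem \ref{inacc_thm} first.

\section{Combinatorial preliminaries}

By an \emph{interval} we always mean a set of the form $I = (\gamma, \delta]$ with
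$\gamma < \delta < \kappa$, and we write $I^- = \gamma$ and $I^+ = \delta$. Intervals are clopen in the order
topology. A \emph{gap} of a set of ordinals $C$ is an interval whose endpoints are consecutive elements of
$C$. If $C$ is club in $\beta$, then each ordinal strictly between $\min(C)$ and $\beta$ lies either in
$\acc(C)$ or in a unique gap of $C$. We say that \emph{cofinally many} gaps of $C$ have some property if the
right endpoints of those gaps are cofinal in $\beta$.

The \emph{columns} of a set $Z \subseteq \lambda \times \kappa$ are the sets $\{\gamma \mid (j, \gamma) \in Z\}$
for $j < \lambda$. The following properties of diamond are standard.

\begin{fact} \label{diamond_fact}
  Suppose $S \subseteq \kappa$, $\diamondsuit(S)$ holds, and $0 < \lambda < \kappa$.
  \begin{enumerate}
    \item There are sets $Z_\alpha \subseteq \lambda \times \alpha$, for $\alpha \in S$, such that
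      $\{\alpha \in S \mid Z_\alpha = Z \cap (\lambda \times \alpha)\}$ is stationary for every
      $Z \subseteq \lambda \times \kappa$.
    \item If $S = \bigcup_{j < \lambda} S_j$, then $\diamondsuit(S_j)$ holds for some $j < \lambda$.
  \end{enumerate}
\end{fact}

The next lemma is our only use of the absence of a thread. The argument is known; compare
\cite{hayut_lh} and the proof of the club-guessing lemma in \cite{rinot_regular}.

\begin{lemma} \label{gap_lemma}
  Suppose $\vec{\mc C}$ is a $\square(\kappa, {<}\kappa)$-sequence, $\theta$ is an infinite cardinal with
  $\theta^+ < \kappa$, and $|\mc C_\alpha| \leq \theta$ for all $\alpha$ in a stationary set $S$. Then, for
  every club $D \subseteq \kappa$, there is a club $D^\circ \subseteq \acc(D)$ such that, for all
  $\alpha \in D^\circ$ and $C \in \mc C_\alpha$, cofinally many gaps of $C$ meet $D$.
\end{lemma}

\begin{proof}
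  If not, then Fodor's Lemma gives $\epsilon < \kappa$ such that
  \[
    U_\alpha := \{C \in \mc C_\alpha \mid D \cap (\epsilon, \alpha) \subseteq \acc(C)\}
  \]
  is non-empty for unboundedly many $\alpha$. If $C \in U_\alpha$ and $\gamma \in D \cap (\epsilon, \alpha)$, then
  $C \cap \gamma \in U_\gamma$. So the sets $U_\gamma$, for $\gamma \in S \cap D$ above $\epsilon$, are the
  levels of a tree of height $\kappa$ under end-extension. These levels have size at most $\theta$ and
  $\theta^+ < \kappa$, so the tree has a cofinal branch by a lemma of Kurepa
  (see \cite[Proposition 7.9]{kanamori}). The union of this branch is a thread, which is a contradiction.
\end{proof}

We will also use a counting lemma.

\begin{lemma} \label{counting_lemma}
  Suppose $\sigma$ is an infinite cardinal, $C$ is club in a limit ordinal $\delta$, $Y$ is a set of ordinals,
  and $\mc G_\xi$ is a set of intervals for each $\xi \in Y$. Suppose that, for each $\zeta \in Y$, cofinally
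  many gaps $G$ of $C$ satisfy
  \[
    |\{\xi \in Y \cap \zeta \mid G \notin \mc G_\xi\}| \leq \sigma.
  \]
  Then, for all but at most $\sigma^{++}$ many $\xi \in Y$, cofinally many gaps of $C$ lie in $\mc G_\xi$.
\end{lemma}

\begin{proof}
  Suppose there are more than $\sigma^{++}$ exceptions. Choose $\nu \in \{\sigma^+, \sigma^{++}\}$ different
  from $\cf(\delta)$, and choose $\zeta \in Y$ with at least $\nu$ exceptions below it. For each exception $\xi$,
  the gaps of $C$ in $\mc G_\xi$ are bounded below $\delta$. Since $\nu$ is regular and $\nu \neq \cf(\delta)$,
  a single bound works for $\nu$ many $\xi < \zeta$. A gap above this bound is missing from $\mc G_\xi$ for
  all of these $\xi$, contrary to the hypothesis for $\zeta$.
\end{proof}

\section{Souslin trees at inaccessible cardinals} \label{inacc_sect}

This section contains the proof of Theorem \ref{inacc_thm}. Intersecting $S$ with a club and using
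Fact \ref{diamond_fact}(2), we may assume that $S$ consists of uncountable strong limit cardinals and is
disjoint from $S^\kappa_\nu$ for a fixed $\nu \in \{\aleph_0, \aleph_1\}$. Then $S$ reflects at no regular
cardinal.

Let $\langle A_\alpha \mid \alpha \in S \rangle$ be a $\diamondsuit(S)$-sequence. For $\alpha \in S$ and a
cardinal $\rho < \alpha$, let
\[
  \Gamma_{\alpha, \rho} = \{\gamma < \alpha \mid \rho < \cf(\gamma) < \gamma \text{ and } |A_\alpha \cap \gamma| = \gamma\}.
\]
Let $T$ be the set of $\alpha \in S$ such that $\Gamma_{\alpha, \rho}$ is cofinal in $\alpha$ for every
$\rho < \alpha$. If $A \subseteq \kappa$ is cofinal, then $\{\gamma \mid |A \cap \gamma| = \gamma\}$ is a club,
so for each $\rho < \kappa$ it contains unboundedly many singular cardinals of cofinality greater than $\rho$.
It follows that $A_\alpha = A \cap \alpha$ for some $\alpha \in T$.

Call a club $E$ in a limit ordinal $\beta$ \emph{safe} if $\sup(\nacc(E) \cap A_\alpha) = \alpha$ for every
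limit point $\alpha$ of $E$ that lies in $T$, including $\alpha = \beta$. Let $\mc E_\beta$ be the set of all safe
clubs in $\beta$. Then $|\mc E_\beta| < \kappa$, and the coherence and guessing requirements of
$\boxtimes^-(S, {<}\kappa)$ are immediate. It remains to see that each $\mc E_\beta$ is non-empty.

\begin{lemma}
  Every limit ordinal $\beta < \kappa$ has a safe club. Moreover, if $\beta$ is a singular cardinal and
  $\mc R$ is a family of fewer than $\cf(\beta)$ subsets of $\beta$, each of size $\beta$, then there is a safe
  club $E$ in $\beta$ such that $\nacc(E)$ meets every member of $\mc R$.
\end{lemma}

\begin{proof}
  We argue by induction on $\beta$.

  \textbf{Case 1: $\beta = \omega$, or $\beta$ is not a cardinal.} Some final segment of $\beta$ has no limit
  point in $T$, and it is therefore safe.

  \textbf{Case 2: $\beta$ is regular and uncountable.} Let $F$ be a club in $\beta$ disjoint from $S$. If
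  $\beta \notin T$, then $F$ is safe. If $\beta \in T$, then $A_\beta$ is cofinal in $\beta$. Thin out $F$ so that
  each gap contains a point of $A_\beta \setminus F$, and add one such point from each gap.

  \textbf{Case 3: $\beta$ is a singular cardinal.} Let $\rho = \max(\cf(\beta), \aleph_1)$. Build an increasing
  sequence $\langle F_\xi \mid \xi < \nu \rangle$ of subsets of $(\rho, \beta)$, each of size at most $\rho$,
  such that $F_0$ is cofinal in $\beta$ and $F_{\xi+1} \cap \Gamma_{\alpha, \rho}$ is cofinal in $\alpha$ whenever
  $\alpha \in T$ is a limit point of $F_\xi$. This is possible because $F_\xi$ has at most $\rho$ limit points,
  each of which is above $\rho$ and has cofinality at most $\rho$. Let $F$ be the closure of
  $\bigcup_{\xi < \nu} F_\xi$ in $\beta$. A limit point of $F$ whose cofinality is not $\nu$ is a limit point
  of some $F_\xi$. Hence $F \cap \Gamma_{\alpha, \rho}$ is cofinal in $\alpha$ for every limit point
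  $\alpha \in T$ of $F$.

  As $|F| \leq \rho$, the set $X \setminus F$ is cofinal in $\beta$ for each $X \in \mc R$. We can thus choose
  points $a_X \in X \setminus F$ that lie in distinct gaps of $F$. The club
  $F' = F \cup \{a_X \mid X \in \mc R\}$ has the same limit points as $F$.

  Consider a gap $G$ of $F'$ such that $G^+ \in F$ and $G^+$ is a singular cardinal of cofinality greater than
  $\rho$. Apply the inductive hypothesis to $G^+$ and the family
  \[
    \{A_\alpha \cap (G^-, G^+) \mid \alpha \in T \text{ is a limit point of } F \text{ and } |A_\alpha \cap G^+| = G^+\},
  \]
  which has size at most $\rho$, to get a safe club $E^G$ in $G^+$. Let $E$ be the union of $F'$ and the sets
  $E^G \cap G$ for all such $G$. Then $E$ is club in $\beta$, and $a_X \in \nacc(E)$ for all $X \in \mc R$.

  Let $\alpha \in T$ be a limit point of $E$. If $\alpha$ lies in a gap $G$ of $F'$, then $E$ agrees with the safe
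  club $E^G$ on a final segment of $\alpha$. Otherwise, $\alpha$ is a limit point of $F$. Every
  $\gamma \in F \cap \Gamma_{\alpha, \rho}$ above $\min(F)$ has cofinality greater than $|F'|$, so it is the right
  endpoint of a gap of $F'$, and we placed a point of $\nacc(E) \cap A_\alpha$ in that gap. In both situations,
  $\sup(\nacc(E) \cap A_\alpha) = \alpha$.
\end{proof}

Theorem \ref{inacc_thm} follows.

\section{Walks, guessing, and stabilization} \label{stab_sect}

We now start on Theorem \ref{main_thm}. Two difficulties arise that were absent from Section
\ref{inacc_sect}. Our clubs must have only $\mu$ many initial segments at each level, and the clubs of
$\vec{\mc C}$ may have $\mu$ many limit points. The plan is as follows. Inside each gap of a club from
$\vec{\mc C}$, we walk down until we reach an interval that splits into many pieces. There we meet many
guesses at once, by inserting one point into each piece. The inserted points are coded by a single small
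object, called a selector. The two stabilization lemmas of this section fix, independently of the set to be
guessed, where the walks stop and how large the selectors are.

For the rest of the paper, $\mu$, $\vec{\mc C}$, and $S$ are as in Theorem \ref{main_thm}, $\kappa = \mu^+$,
and $\sigma = \cf(\mu)$. By Fact \ref{diamond_fact}(2), we may shrink $S$ and fix a cardinal $\theta$ such that
\[
  \sigma^{++} \leq \theta < \mu, \quad \text{and} \quad |\mc C_\alpha|, \cf(\alpha) \leq \theta \text{ for all } \alpha \in S.
\]
Let $\tau = \theta^+$. Fix an increasing sequence of cardinals $\langle \nu_i \mid i < \sigma \rangle$, cofinal in
$\mu$, such that $\nu_0 \geq \tau$ and the cardinals $\mu_i := 2^{\nu_i}$ are strictly increasing. Note that
$\mu_i^\sigma = \mu_i < \mu$. From now on, clubs in $\kappa$ are assumed to consist of limit ordinals, and
$D^\circ$ is as in Lemma \ref{gap_lemma}.

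A \emph{test} is a family of at most $\tau$ cofinal subsets of $\kappa$. Our first lemma is a variant of the
usual derivation of $\diamondsuit^*$ from cardinal arithmetic, which originates in \cite{gregory}.

\begin{lemma} \label{list_lemma}
  There are families $L_{\gamma, i} \subseteq \mc P(\gamma)$, for $\gamma < \kappa$ and $i < \sigma$, increasing in
  $i$ and with $|L_{\gamma, i}| \leq \mu_i$, such that for every test $\mc A$ there is a club
  $D_{\mc A} \subseteq \kappa$ for which the following hold.
  \begin{enumerate}
    \item $S_{\mc A} := \{\alpha \in S \mid A \cap \alpha \in L_{\alpha, 0} \text{ for all } A \in \mc A\}$ is stationary.
    \item If $\delta \in D_{\mc A}$ and $\cf(\delta) > \sigma$, then there is $i < \sigma$ such that
      $A \cap \delta \in L_{\delta, i}$ for all $A \in \mc A$.
    \item If $J$ is an interval and $\delta \in D_{\mc A} \cap J$, then there are $\alpha \in (J^-, \delta)$ and
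      $i < \sigma$ such that $A \cap \alpha \in L_{J^+, i}$ and $\sup(A \cap \alpha) = \alpha$ for all $A \in \mc A$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Let $\langle Z_\alpha \mid \alpha \in S \rangle$ be given by Fact \ref{diamond_fact}(1) with $\lambda = \tau$.
  Write each $\gamma + 1$ as an increasing union $\bigcup_{i < \sigma} B_{\gamma, i}$, with
  $\gamma \in B_{\gamma, 0}$ and $|B_{\gamma, i}| \leq \nu_i$. Let $L_{\gamma, i}$ consist of all columns of the sets
  $\bigcup_{\alpha \in b} Z_\alpha$, for $b \subseteq S \cap B_{\gamma, i}$.

  Given $\mc A$, choose $Z \subseteq \tau \times \kappa$ having every member of $\mc A$ as a column. Let $T$ be the
  stationary set of $\alpha \in S$ such that $Z_\alpha = Z \cap (\tau \times \alpha)$ and $\alpha$ is a limit point
  of every member of $\mc A$. Let $D_{\mc A}$ be the set of limit points of $T$ below $\kappa$. Clause (1) holds
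  since $T \subseteq S_{\mc A}$. For (2), take $i$ such that $T \cap \delta \cap B_{\delta, i}$ is cofinal in
  $\delta$. For (3), take $\alpha \in T \cap (J^-, \delta)$ and $i$ with $\alpha \in B_{J^+, i}$.
\end{proof}

We next set up the walks. Fix $C_\delta \in \mc C_\delta$ for each limit $\delta < \kappa$, and let
$C_{\delta+1} = \{\delta\}$ for all $\delta < \kappa$. The \emph{children} of an interval $I$ are the gaps of
$\{I^-\} \cup (C_{I^+} \cap I)$. They are pairwise disjoint subintervals of $I$ with right endpoints below $I^+$.
A \emph{walk from $I$} is a finite sequence $\langle I_k \mid k \leq n \rangle$ in which $I_0 = I$ and each later
term is a child of the preceding one.

A limit ordinal $\alpha \in I$ either lies in a child of $I$ or is a limit point of $C_{I^+}$, and not both.
Passing to the child containing $\alpha$ for as long as possible, we obtain \emph{the walk from $I$ to $\alpha$}.
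If $I_n$ is its last term, then $C := C_{I_n^+} \cap \alpha$ belongs to $\mc C_\alpha$. Moreover, for
$\epsilon \in C \cap I_n$, the children of $I_n$ that meet $(\epsilon, \alpha)$ are exactly the gaps of
$C \setminus \epsilon$.

\begin{definition}
  Suppose $D \subseteq \kappa$ is a club, $I$ is an interval, and $i < \sigma$.
  \begin{enumerate}
    \item $w_D(I)$ is the number of children of $I$ that meet $D$.
    \item $\mc N^i_D(I)$ is the set of last terms of those walks $\langle I_k \mid k \leq n \rangle$ from $I$ for
      which $w_D(I_n) > \mu_i$ and $w_D(I_k) \leq \mu_i$ for all $k < n$.
    \item If $I$ meets $D$, then $e_D(I) = \max(D \cap I)$.
  \end{enumerate}
\end{definition}

If $w_D(I) > \mu_i$, then $\mc N^i_D(I) = \{I\}$. Otherwise, $\mc N^i_D(I)$ is the union of the sets
$\mc N^i_D(J)$ over the children $J$ of $I$ that meet $D$. By induction on $I^+$, it follows that
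$\mc N^i_D(I)$ consists of at most $\mu_i$ pairwise disjoint subintervals of $I$.

We also need to choose points of cofinality greater than $\sigma$ in a way that varies little with $D$. For each
limit $\delta < \kappa$ with $\cf(\delta) \leq \sigma$, fix a cofinal set $c_\delta \subseteq \delta$ of size at most
$\sigma$. For intervals $I$ that meet $D \cap S^\kappa_{>\sigma}$, define a point
$d_D(I) \in I \cap D \cap S^\kappa_{>\sigma}$ by recursion on $I^+$, as follows. Let $\delta = e_D(I)$. If
$\cf(\delta) > \sigma$, let $d_D(I) = \delta$. Otherwise, let $\gamma \in c_\delta \cap I$ be least such that
$(I^-, \gamma]$ meets $D \cap S^\kappa_{>\sigma}$, and let $d_D(I) = d_D((I^-, \gamma])$.

\begin{definition}
  Suppose $D' \subseteq D$ are clubs in $\kappa$ and $I$ is an interval.
  \begin{enumerate}
    \item $I$ is \emph{$(D, D')$-rich} if, for every $i < \sigma$, there is $N \in \mc N^i_D(I)$ with
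      $w_{D'}(N) > \mu_i$.
    \item $I$ is \emph{$(D, D')$-stable} if $d_D(I)$ is defined and belongs to $D'$, and both $I$ and
      $(I^-, d_D(I)]$ are $(D, D')$-rich.
  \end{enumerate}
\end{definition}

\begin{lemma} \label{first_stab}
  There is a club $D \subseteq \kappa$ such that, for every club $D' \subseteq D$ and every test $\mc A$, there is
  $\alpha \in S_{\mc A}$ such that every $C \in \mc C_\alpha$ satisfies:
  \begin{enumerate}
    \item cofinally many gaps of $C$ are $(D, D')$-stable;
    \item for cofinally many gaps $J$ of $C$, $J$ meets $D$ and cofinally many gaps of $C_{e_D(J)}$ are
      $(D, D')$-stable.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Suppose not. A counterexample $(D', \mc A)$ for $D$ remains one if $D'$ is replaced by a smaller club. We can
  therefore build a decreasing sequence of clubs $\langle D_\xi \mid \xi \leq \tau \rangle$ and tests
  $\langle \mc A_\xi \mid \xi < \tau \rangle$ such that, for all $\xi < \tau$:
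  \begin{itemize}
    \item $(D_{\xi+1}, \mc A_\xi)$ is a counterexample for $D_\xi$;
    \item $D_{\xi+1} \subseteq D_\xi^\circ$;
    \item for all $i < \sigma$, every element of $D_{\xi+1}$ is a limit point of $D_\xi^\circ \cap S^\kappa_{>\mu_i}$.
  \end{itemize}
  We abbreviate $(D_\xi, D_{\xi+1})$-rich and $(D_\xi, D_{\xi+1})$-stable to $\xi$-rich and $\xi$-stable.

  \begin{claim} \label{rich_claim}
    For each interval $I$, there are at most $\sigma$ many $\xi < \tau$ such that $I$ meets $D_{\xi+1}$ and is not
    $\xi$-rich.
  \end{claim}

  \begin{proof}
    Fix $i < \sigma$. Let $n_\xi$ be the least $n$ for which there is a walk $\langle I_k \mid k \leq n \rangle$ from
    $I$ with $w_{D_\xi}(I_n) > \mu_i$, or $\omega$ if there is none. This is non-decreasing in $\xi$, so
    $n_\xi = n_{\xi+1}$ for all but countably many $\xi$.

    Suppose $I$ meets $D_{\xi+1}$ and $n_\xi = n_{\xi+1}$. Then $I$ contains some $\alpha \in D_\xi^\circ$ with
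    $\cf(\alpha) > \mu_i$. The last term of the walk from $I$ to $\alpha$ has at least $\cf(\alpha)$ children that
    meet $D_\xi$, so $n := n_\xi$ is finite. Take a walk $\langle I_k \mid k \leq n \rangle$ from $I$ with
    $w_{D_{\xi+1}}(I_n) > \mu_i$. By the minimality of $n_\xi$, we have $I_n \in \mc N^i_{D_\xi}(I)$. Thus each $i$
    is responsible for only countably many failures of richness.
  \end{proof}

  \begin{claim} \label{stable_claim}
    If $\zeta < \tau$ and an interval $I$ meets $D_\zeta$, then $I$ is $\xi$-stable for all but at most $\sigma$
    many $\xi < \zeta$.
  \end{claim}

  \begin{proof}
    For any interval $J$, let $Q(J)$ be the set of those values $d_{D_\xi}(J)$, for $\xi < \tau$, that are defined.
    We first show that $|Q(J)| \leq \sigma$, by induction on $J^+$. The ordinals $e_{D_\xi}(J)$ are non-increasing in
    $\xi$, so they take finitely many values $\delta$. Each element of $Q(J)$ is one of these values, or else belongs
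    to $Q((J^-, \gamma])$ for some $\gamma$ in one of the corresponding sets $c_\delta$. This gives the bound.

    Now, for $\xi < \zeta$, the interval $I$ meets $D_{\xi+1}$, so $d_{D_\xi}(I)$ is defined. Each $\delta \in Q(I)$
    lies in $D_\xi \setminus D_{\xi+1}$ for at most one $\xi$. Discard these $\xi$, together with the exceptions in
    Claim \ref{rich_claim} for $I$ and for the intervals $(I^-, \delta]$ with $\delta \in Q(I)$. For all remaining
    $\xi < \zeta$, $I$ is $\xi$-stable.
  \end{proof}

  \begin{claim} \label{club_claim}
    Suppose $C \in \mc C_\delta$. For all but at most $\theta$ many $\xi < \tau$ with $\delta \in D_{\xi+1}$,
    cofinally many gaps of $C$ are $\xi$-stable.
  \end{claim}

  \begin{proof}
    If $\delta \in D_{\zeta+1}$, then $\delta \in D_\zeta^\circ$, so cofinally many gaps of $C$ meet $D_\zeta$. By
    Claim \ref{stable_claim}, we can apply Lemma \ref{counting_lemma} with
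    $Y = \{\xi < \tau \mid \delta \in D_{\xi+1}\}$.
  \end{proof}

  Let $\mc A = \bigcup_{\xi < \tau} \mc A_\xi$, which is a test, and choose $\alpha \in S_{\mc A} \cap D_\tau^\circ$.
  Fix $C \in \mc C_\alpha$. By Claim \ref{club_claim}, clause (1) holds for $C$ and $(D_\xi, D_{\xi+1})$ for all but at
  most $\theta$ many $\xi$. Next, choose a cofinal family of at most $\theta$ gaps of $C$ that meet $D_\tau$. For each
  $J$ in this family, $e_{D_\xi}(J)$ takes finitely many values and belongs to $D_{\xi+1}$ for all but finitely
  many $\xi$. Applying Claim \ref{club_claim} to $C_\delta$ for each of these values $\delta$, we see that clause (2)
  also holds for all but at most $\theta$ many $\xi$.

  Since $|\mc C_\alpha| \leq \theta < \tau$, some $\xi < \tau$ works for all $C \in \mc C_\alpha$. As
  $\alpha \in S_{\mc A_\xi}$, this contradicts the choice of $(D_{\xi+1}, \mc A_\xi)$.
\end{proof}

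Fix $D$ as in Lemma \ref{first_stab}, and write $w$, $\mc N^i$, $e$, $d$ for $w_D$, $\mc N^i_D$, $e_D$, $d_D$. When
$d(G)$ is defined, let $\hat G = (G^-, d(G)]$. For a set of ordinals $C$, let
\[
  \mc N^i[C] = \bigcup \{\mc N^i(G) \mid G \text{ is a gap of } C\}.
\]

We turn to selectors. For an interval $J$ that meets $D$ and for $m < \sigma$, let
\[
  P_m(J) = \{J^- + 1\} \cup \{\min(X \cap J) \mid X \in L_{J^+, m} \text{ and } X \cap (J^-, e(J)) \neq \emptyset\}.
\]
This is a subset of $(J^-, e(J))$ of size at most $\mu_m$, and it increases with $m$. Fix surjections
$p_{J, m} : \mu_m \rightarrow P_m(J)$, and fix distinct sets $x_\gamma \subseteq \mu$ for $\gamma < \kappa$.

\begin{definition}
  Suppose $i, m < \sigma$.
  \begin{enumerate}
    \item A \emph{selector of rank $m$} is a function $f : \mc P(\mu_m) \rightarrow \mu_m$. For an interval $J$ that
      meets $D$, we let $f\langle J \rangle = p_{J, m}(f(x_{J^+} \cap \mu_m))$.
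    \item A set $X \subseteq \kappa$ is \emph{$(i, m)$-available} at an interval $N$ if the set
      \[
        \{x_{J^+} \cap \mu_m \mid J \text{ is a child of } N \text{ meeting } D, \text{ and } X \cap P_m(J) \neq \emptyset\}
      \]
      has size greater than $\mu_i$.
  \end{enumerate}
\end{definition}

For each $m$, there are fewer than $\mu$ selectors of rank at most $m$. Availability persists when $m$ is increased,
and it depends only on $X \cap N^+$.

\begin{lemma} \label{selector_lemma}
  Suppose $N$ is an interval and $i < \sigma$.
  \begin{enumerate}
    \item If $m < \sigma$ and $\mc R$ is a family of at most $\mu_i$ subsets of $\kappa$, then there is a selector $f$
      of rank $m$ such that, whenever $X \in \mc R$ is $(i, m)$-available at $N$, we have $f\langle J \rangle \in X$
      for some child $J$ of $N$ that meets $D$.
    \item If $\mc A$ is a test and $w_{D \cap D_{\mc A}}(N) > \mu_i$, then there is $m < \sigma$ such that every
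      $A \in \mc A$ is $(i, m)$-available at $N$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  (1) Recursively choose, for each available $X \in \mc R$, a child $J_X$ with $X \cap P_m(J_X) \neq \emptyset$, in
  such a way that the sets $x_{J_X^+} \cap \mu_m$ are distinct. Define $f$ at each of these sets so that
  $f\langle J_X \rangle \in X$, and define it arbitrarily elsewhere.

  (2) If a child $J$ meets $D \cap D_{\mc A}$, then, by Lemma \ref{list_lemma}(3), there is $m$ such that $P_m(J)$
  meets every member of $\mc A$. A single $m_0$ works for a family of more than $\mu_i$ children. Since
  $\mu_i^\sigma = \mu_i$ and the sets $x_{J^+}$ are distinct, there is $m \geq m_0$ such that
  $x_{J^+} \cap \mu_m$ takes more than $\mu_i$ values on this family.
\end{proof}

For a test $\mc A$, make the following definitions, taking the value to be $\sigma$ if no suitable ordinal exists:
\begin{itemize}
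  \item $g_{\mc A}(\delta)$ is the least $i < \sigma$ such that $A \cap \delta \in L_{\delta, i}$ for all $A \in \mc A$;
  \item $r^i_{\mc A}(N)$ is the least $m < \sigma$ such that every $A \in \mc A$ is $(i, m)$-available at $N$.
\end{itemize}
Enlarging $\mc A$ cannot decrease either quantity. We will find one test whose values are adequate for every
cofinal set, in the following sense.

\begin{definition}
  Suppose $\mc A$ is a test and $A \subseteq \kappa$.
  \begin{enumerate}
    \item For $i < \sigma$ and a set of intervals $\mc N$, we say that $A$ is \emph{$(\mc A, i)$-visible} in $\mc N$
      if there is $N \in \mc N$ such that $r^i_{\mc A}(N)$ is the least value of $r^i_{\mc A}$ on $\mc N$,
      $r^i_{\mc A}(N) < \sigma$, and $A$ is $(i, r^i_{\mc A}(N))$-available at $N$.
    \item An interval $G$ is \emph{$(\mc A, A)$-good} if $\delta := d(G)$ is defined,
      $i := g_{\mc A}(\delta) < \sigma$, $A \cap \delta \in L_{\delta, i}$, and $A$ is $(\mc A, i)$-visible in
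      $\mc N^i(\hat G)$.
  \end{enumerate}
\end{definition}

\begin{lemma} \label{second_stab}
  There is a test $\mc A$ such that, for every cofinal $A \subseteq \kappa$, there is $\alpha \in S$ such that
  $A \cap \alpha \in L_{\alpha, 0}$ and every $C \in \mc C_\alpha$ satisfies:
  \begin{enumerate}
    \item cofinally many gaps of $C$ are $(\mc A, A)$-good;
    \item for cofinally many gaps $J$ of $C$, $J$ meets $D$ and cofinally many gaps of $C_{e(J)}$ are
      $(\mc A, A)$-good;
    \item for every $i < \sigma$, there are cofinally many $\epsilon \in C$ such that $A$ is $(\mc A, i)$-visible in
      $\mc N^i[C \setminus \epsilon]$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Suppose not. Recursively choose cofinal sets $A_\xi$, for $\xi < \tau$, so that $A_\xi$ is a counterexample for the
  test $\mc A_\xi := \{A_\zeta \mid \zeta < \xi\}$. Let $\mc A_\tau = \{A_\xi \mid \xi < \tau\}$ and
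  $D' = D \cap D_{\mc A_\tau}$. Let $\alpha \in S_{\mc A_\tau}$ be given by Lemma \ref{first_stab} for $D'$ and
  $\mc A_\tau$. Then $A_\xi \cap \alpha \in L_{\alpha, 0}$ for all $\xi < \tau$.

  \begin{claim} \label{visible_claim}
    Suppose $i < \sigma$ and $\mc N$ is a set of intervals with a member $N_0$ such that $w_{D'}(N_0) > \mu_i$. Then
    $A_\xi$ is $(\mc A_\xi, i)$-visible in $\mc N$ for all but at most $\sigma$ many $\xi < \tau$.
  \end{claim}

  \begin{proof}
    Let $m_\xi$ be the least value of $r^i_{\mc A_\xi}$ on $\mc N$. This is non-decreasing in $\xi$, and
    $m_\xi \leq r^i_{\mc A_\tau}(N_0) < \sigma$ by Lemma \ref{selector_lemma}(2). Hence $m_\xi = m_{\xi+1}$ for all but
    at most $\sigma$ many $\xi$. For such $\xi$, choose $N \in \mc N$ with $r^i_{\mc A_{\xi+1}}(N) = m_\xi$. Then
    $r^i_{\mc A_\xi}(N) = m_\xi$ as well, and $A_\xi$ is $(i, m_\xi)$-available at $N$ because
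    $A_\xi \in \mc A_{\xi+1}$.
  \end{proof}

  Suppose $G$ is a $(D, D')$-stable interval, and let $\delta = d(G)$. By Lemma \ref{list_lemma}(2),
  $g_{\mc A_\tau}(\delta) < \sigma$. So, for all but at most $\sigma$ many $\xi$, the ordinals $g_{\mc A_\xi}(\delta)$ and
  $g_{\mc A_{\xi+1}}(\delta)$ have a common value $i < \sigma$, and then $A_\xi \cap \delta \in L_{\delta, i}$. Since
  $\hat G$ is $(D, D')$-rich, Claim \ref{visible_claim} applies to $\mc N^i(\hat G)$ for every $i < \sigma$. Therefore
  $G$ is $(\mc A_\xi, A_\xi)$-good for all but at most $\sigma$ many $\xi$. By Lemma \ref{counting_lemma}, a club with
  cofinally many $(D, D')$-stable gaps has cofinally many $(\mc A_\xi, A_\xi)$-good gaps for all but at most $\theta$
  many $\xi$.

  Fix $C \in \mc C_\alpha$. Apply the last observation to $C$, and also to $C_{e(J)}$ for each $J$ in a cofinal family
  of at most $\theta$ gaps as in Lemma \ref{first_stab}(2). This shows that (1) and (2) hold for $C$ and
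  $(\mc A_\xi, A_\xi)$ for all but at most $\theta$ many $\xi$. For every $\epsilon \in C$, some gap of
  $C \setminus \epsilon$ is $(D, D')$-rich, so Claim \ref{visible_claim} applies to $\mc N^i[C \setminus \epsilon]$ for
  every $i$. Letting $\epsilon$ range over a cofinal subset of $C$ of size at most $\theta$, we get the same conclusion
  for (3).

  Since $|\mc C_\alpha| \leq \theta$, some $\xi < \tau$ works for all $C \in \mc C_\alpha$, contradicting the choice of
  $A_\xi$.
\end{proof}

\section{Souslin trees at successors of singular cardinals}

We now complete the proof of Theorem \ref{main_thm}. Fix a test $\mc A$ as in Lemma \ref{second_stab}, and write $g$
and $r^i$ for $g_{\mc A}$ and $r^i_{\mc A}$. Also fix a well-ordering of the set of selectors. If $\mc M$ is a set of
intervals, then a \emph{limit of $\mc M$} is a limit point of $\{N^+ \mid N \in \mc M\}$.

Call an interval $I$ \emph{active} if $g(I^+) < \sigma$. Suppose $I$ is active and $i = g(I^+)$. Let
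\[
  \mc M(I) = \{N \in \mc N^i(I) \mid r^i(N) < \sigma\}.
\]
For $N \in \mc M(I)$, let $\mc R_I(N)$ be the union of the following families:
\begin{enumerate}
  \item[(R1)] $L_{I^+, i}$, provided that $r^i(N)$ is the least value of $r^i$ on $\mc M(I)$;
  \item[(R2)] $L_{\alpha, 0}$, for each limit $\alpha > N^+$ of $\mc M(I)$ such that $r^i(N) \leq r^i(M)$ for all
    $M \in \mc M(I)$ with $N^+ < M^+ < \alpha$.
\end{enumerate}
These are the guesses that we try to meet inside $N$. The condition on ranks in (R2) is what will keep the number
of initial segments small.

Since $|\mc M(I)| \leq \mu_i$, we have $|\mc R_I(N)| \leq \mu_i$. Let $f_{I, N}$ be the least selector of rank
$r^i(N)$ that satisfies Lemma \ref{selector_lemma}(1) for $N$, $i$, and $\mc R_I(N)$.

We define clubs $E_\beta \subseteq \beta$ by recursion on limit ordinals $\beta < \kappa$, together with three kinds of
auxiliary sets. Below, $f$ is a selector, $J$ is an interval that meets $D$, $N$ is an interval, and $I$ is an active
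interval.
\begin{align*}
  h(J, f) &= \{f\langle J \rangle, e(J)\} \cup (E_{e(J)} \setminus f\langle J \rangle), \\
  H(N, f) &= (C_{N^+} \cap N) \cup \{N^+\} \cup \bigcup \{h(J, f) \mid J \text{ is a child of } N \text{ meeting } D\}, \\
  F(I) &= \text{the closure in } \kappa \text{ of } \bigcup \{H(N, f_{I, N}) \mid N \in \mc M(I)\}, \\
  E_\beta &= C_\beta \cup \bigcup \{F(\hat G) \mid G \text{ is a gap of } C_\beta, \ \hat G \text{ is defined and active}\}.
\end{align*}
The definition of $E_\beta$ involves $E_\delta$ only for $\delta < \beta$, so the recursion is legitimate. The sets
$h(J, f)$, $H(N, f)$, and $F(I)$ are closed subsets of $J$, $N$, and $I$, respectively, and $E_\beta$ is club in $\beta$.
Because intervals are clopen, we have
\begin{gather*}
  H(N, f) \cap J = h(J, f) \cup \{J^+\}, \qquad F(I) \cap N = H(N, f_{I, N}), \\
  E_\beta \cap G = F(\hat G) \cup \{G^+\}
\end{gather*}
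for all $J$, $N$, and $G$ occurring in the corresponding unions. Consequently, in the same situations,
\begin{equation} \label{nacc_eq}
  \begin{gathered}
    \nacc(h(J, f)) \subseteq \nacc(H(N, f)), \qquad \nacc(H(N, f_{I, N})) \subseteq \nacc(F(I)), \\
    \nacc(F(\hat G)) \subseteq \nacc(E_\beta).
  \end{gathered}
\end{equation}

\begin{lemma} \label{hit_lemma}
  Suppose $A \subseteq \kappa$.
  \begin{enumerate}
    \item Suppose $I$ is active, $i = g(I^+)$, $N \in \mc M(I)$, and $A$ is $(i, r^i(N))$-available at $N$. If
      $A \cap \delta \in \mc R_I(N)$ for some $\delta \geq N^+$, then $\nacc(F(I)) \cap A \cap N \neq \emptyset$.
    \item If $\beta$ is a limit ordinal and $G$ is an $(\mc A, A)$-good gap of $C_\beta$, then
      $\nacc(E_\beta) \cap A \cap G \neq \emptyset$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  In (1), the set $A \cap \delta$ is also $(i, r^i(N))$-available at $N$, so $f_{I, N}\langle J \rangle \in A$ for some
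  child $J$ of $N$ that meets $D$. This point is the minimum of $h(J, f_{I, N})$, so \eqref{nacc_eq} applies. For (2),
  apply (1) and (R1) with $I = \hat G$, $\delta = d(G)$, and $N$ a witness to visibility, and then use \eqref{nacc_eq}.
\end{proof}

\begin{lemma} \label{guess_lemma}
  For every cofinal $A \subseteq \kappa$, there is $\alpha \in S$ such that
  $\sup(\nacc(E_\beta) \cap A \cap \alpha) = \alpha$ whenever $\alpha$ is a limit point of $E_\beta$.
\end{lemma}

\begin{proof}
  Let $\alpha$ be given by Lemma \ref{second_stab}. We argue by induction on $\beta$. Suppose $\alpha$ is a limit point
  of $E_\beta$. If $\alpha$ is a limit point of $C_\beta$, then $C_\beta \cap \alpha \in \mc C_\alpha$, and we are done by
  Lemmas \ref{second_stab}(1) and \ref{hit_lemma}(2).

  Otherwise, $\alpha$ lies in a gap $G$ of $C_\beta$, the interval $I := \hat G$ is defined and active, and $\alpha \in I$
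  is a limit point of $F(I)$. Let $i = g(I^+)$. By \eqref{nacc_eq}, it suffices to show that $\alpha$ is a limit point of
  $\nacc(F(I)) \cap A$. There are three cases.

  \textbf{Case 1: $\alpha \in N \in \mc M(I)$, and $\alpha$ lies in a child $J$ of $N$.} Then $J$ meets $D$, and $F(I)$
  agrees with $E_{e(J)}$ on a final segment of $\alpha$. As $e(J) < \beta$, the inductive hypothesis applies.

  \textbf{Case 2: $\alpha \in N \in \mc M(I)$, and $\alpha$ lies in no child of $N$.} Then
  $C_{N^+} \cap \alpha \in \mc C_\alpha$. By Lemmas \ref{second_stab}(2) and \ref{hit_lemma}(2), there are children $J$ of
  $N$, cofinally below $\alpha$, that meet $D$ and for which $\nacc(E_{e(J)}) \cap A$ is cofinal in $e(J)$. Since
  $f_{I, N}\langle J \rangle < e(J)$, the set $\nacc(h(J, f_{I, N}))$ meets $A$ for each such $J$. Now use \eqref{nacc_eq}.

  \textbf{Case 3: $\alpha$ lies in no member of $\mc M(I)$.} Then $\alpha$ is a limit of $\mc M(I)$. Let
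  $\langle I_k \mid k \leq n \rangle$ be the walk from $I$ to $\alpha$. We have $w(I_k) \leq \mu_i$ for all $k \leq n$.
  Indeed, the first exception would be a member of $\mc N^i(I)$ containing $\alpha$, and so it would meet other members
  of $\mc N^i(I)$, which is impossible.

  Let $C = C_{I_n^+} \cap \alpha \in \mc C_\alpha$. It follows that, for all $\epsilon \in C \cap I_n$,
  \[
    \mc N^i[C \setminus \epsilon] = \{N \in \mc N^i(I) \mid N \subseteq (\epsilon, \alpha)\}.
  \]
  By Lemma \ref{second_stab}(3), $A$ is $(\mc A, i)$-visible in this set for cofinally many $\epsilon$. Fix such an
  $\epsilon$ and a witness $N$. Then $N \in \mc M(I)$. Every $M \in \mc M(I)$ with $N^+ < M^+ < \alpha$ belongs to
  $\mc N^i[C \setminus \epsilon]$, and hence satisfies $r^i(N) \leq r^i(M)$. By (R2),
  $A \cap \alpha \in L_{\alpha, 0} \subseteq \mc R_I(N)$. Lemma \ref{hit_lemma}(1) now gives a point of
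  $\nacc(F(I)) \cap A$ in $(\epsilon, \alpha)$.
\end{proof}

It remains to count initial segments.

\begin{lemma} \label{width_lemma}
  For every limit ordinal $\eta < \kappa$, the set $\{E_\beta \cap \eta \mid \beta \in \acc(\kappa)\}$ has size at most $\mu$.
\end{lemma}

\begin{proof}
  Call an interval $J$ \emph{low} if $J^+ < \eta$. An interval that is not low either has $\eta$ as an element or lies
  entirely above $\eta$.

  Each set $C_\delta \cap \eta$ is finite, or is the union of a finite set and a member of $\mc C_\gamma$ for some
  $\gamma \leq \eta$. So there are at most $\mu$ such sets. If $I^- < \eta$, then the set of low children of $I$ is
  determined by $I^-$ and $C_{I^+} \cap \eta$, and otherwise it is empty. Hence, as $I$ varies, there are at most $\mu$
  possibilities for the set of low children of $I$.

  \begin{claim} \label{low_claim}
    For each $i < \sigma$, as $I$ varies over all intervals, there are at most $\mu$ possibilities for the set of low
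    members of $\mc N^i(I)$.
  \end{claim}

  \begin{proof}
    There are at most $\mu$ low intervals, so we need only consider $I$ with $\eta \in I$. Let
    $\langle I_k \mid k \leq n \rangle$ be the walk from $I$ to $\eta$, and let $\ell \leq n + 1$ be greatest such that
    $w(I_k) \leq \mu_i$ for all $k < \ell$. The set in question is
    \[
      \bigcup \{\mc N^i(J) \mid J \text{ is a low child of } I_k \text{ for some } k < \ell\},
    \]
    so it is determined by finitely many sets of low children.
  \end{proof}

  For an active interval $I$, let $\varphi_I$ be the function $N \mapsto f_{I, N}$, restricted to the low members of
  $\mc M(I)$.

  \begin{claim} \label{phi_claim}
    There are at most $\mu$ functions of the form $\varphi_I$.
  \end{claim}

  \begin{proof}
    Let $i = g(I^+)$, and let $\mc M_0$ be the domain of $\varphi_I$, which we may assume to be non-empty. By Claim
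    \ref{low_claim}, there are at most $\mu$ possibilities for $(i, \mc M_0)$. If $\mc M_0 = \mc M(I)$, let $m$ be the
    least value of $r^i$ on $\mc M(I)$. Otherwise, let $N_0$ be the member of $\mc M(I) \setminus \mc M_0$ with the least
    right endpoint, and let $m = r^i(N_0)$. In both cases, $m < \sigma$.

    Suppose $N \in \mc M_0$ and $r^i(N) > m$. Then (R1) contributes nothing to $\mc R_I(N)$. If $N_0$ is defined, then it
    prevents every $\alpha > N_0^+$ from contributing through (R2). Moreover, all limits of $\mc M_0$ are at most $N_0^+$,
    and every member of $\mc M(I)$ with right endpoint below $N_0^+$ is in $\mc M_0$. So, in both cases, $\mc R_I(N)$ is
    the family obtained from (R2) with $\mc M_0$ in place of $\mc M(I)$. It follows that $f_{I, N}$ is determined by $N$,
    $i$, and $\mc M_0$.

    Thus $\varphi_I$ is determined by $i$, $\mc M_0$, $m$, and its restriction to $\{N \in \mc M_0 \mid r^i(N) \leq m\}$.
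    This restriction maps a fixed set of size at most $\mu_i$ to selectors of rank at most $m$. Since $\mu$ is a strong
    limit, there are fewer than $\mu$ such maps.
  \end{proof}

  Consider the following subsets of $\eta$:
  \begin{align*}
    U_\beta &= \bigcup \{F(\hat G) \mid G \text{ is a low gap of } C_\beta, \ \hat G \text{ is defined and active}\}, \\
    V_I &= \text{the closure in } \eta \text{ of } \bigcup \{H(N, f_{I, N}) \mid N \in \mc M(I) \text{ is low}\}, \\
    W_{N, f} &= \bigcup \{h(J, f) \mid J \text{ is a low child of } N \text{ meeting } D\}.
  \end{align*}
  The set $U_\beta$ is determined by $C_\beta \cap \eta$, the set $V_I$ by $\varphi_I$, and the set $W_{N, f}$ by $f$ and
  the low children of $N$. So there are at most $\mu$ sets of each kind. Let $\mc B$ be the Boolean algebra of subsets
  of $\eta$ generated by these sets, the sets $C_\delta \cap \eta$, and the ordinals below $\eta$. Then
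  $|\mc B| \leq \mu$.

  We finish by showing, by induction on $\beta$, that $E_\beta \cap \eta \in \mc B$. Consider intervals with right
  endpoints below $\beta$. By the inductive hypothesis, every $h(J, f) \cap \eta$ is in $\mc B$. Among pairwise disjoint
  intervals, at most one has $\eta$ as an element. Therefore:
  \begin{itemize}
    \item $H(N, f) \cap \eta$ is the union of $(C_{N^+} \cup \{N^+\}) \cap N \cap \eta$, the set $W_{N, f}$, and at most one
      set $h(J, f) \cap \eta$;
    \item $F(I) \cap \eta$ is the union of $V_I$ and at most one set $H(N, f) \cap \eta$;
    \item $E_\beta \cap \eta$ is the union of $C_\beta \cap \eta$, the set $U_\beta$, and at most one set $F(I) \cap \eta$.
  \end{itemize}
  These sets belong to $\mc B$ in turn.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main_thm}]
  For each limit ordinal $\alpha < \kappa$, let
  \[
    \mc E_\alpha = \{E_\beta \cap \alpha \mid \beta \in \acc(\kappa) \text{ and } \alpha \text{ is a limit point of } E_\beta\}.
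  \]
  Then $E_\alpha \in \mc E_\alpha$, and the sequence $\langle \mc E_\alpha \mid \alpha \in \acc(\kappa) \rangle$ is coherent.
  It has width ${<}\kappa$ by Lemma \ref{width_lemma}, and it witnesses $\boxtimes^-(S, {<}\kappa)$ by Lemma
  \ref{guess_lemma}. Since $\diamondsuit(S)$ implies $\diamondsuit(\kappa)$, Fact \ref{tree_fact} gives a $\kappa$-Souslin
  tree.
\end{proof}

\end{document}
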